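\documentclass{amsart}

\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\renewcommand\theenumi{\roman{enumi}}

\newcounter{alinea}
\numberwithin{alinea}{section}
\newenvironment{alinea}[1][]{\par\medskip\noindent
\refstepcounter{alinea}\thealinea.~%
\if\relax\detokenize{#1}\relax\else\textbf{#1.}~\fi\ignorespaces}%
{\par\smallskip}
\numberwithin{equation}{alinea}

\swapnumbers
\newtheorem{theorem}[alinea]{Theorem}
\newtheorem{lemma}[alinea]{Lemma}
\newtheorem{subtheorem}[equation]{Theorem}
\newtheorem{subproposition}[equation]{Proposition}
\newtheorem{subcorollary}[equation]{Corollary}

\newcommand\Z{\mathbf{Z}}
\newcommand\R{\mathbf{R}}
\newcommand\CC{\mathbf{C}}
\newcommand\PP{\mathbf{P}}
\newcommand\OO{\mathscr{O}}
\newcommand\lieg{\mathfrak{g}}
\newcommand\liet{\mathfrak{t}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\eps{\varepsilon}
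\newcommand\pt{\mathrm{pt}}
\newcommand\inner[1]{\langle#1\rangle}

\begin{document}

\title{Quantum splitting properties of moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The cohomology of a compact Hamiltonian torus manifold is additively
the sum of the cohomologies of the critical manifolds of the moment
map.  We show that the ordinary, non-equivariant, big quantum
cohomology splits generically in the same proportions as a ring.  In
particular it is generically semisimple whenever the fixed points are
isolated.  No K\"ahler or positivity hypothesis is needed.  The reason
is that, for every Hamiltonian action of a compact connected Lie group,
the even equivariant quantum cohomology differs from the ordinary one
only by a change of variables.  We give applications to rational
connectedness, closed characteristics, Calabi quasimorphisms and
coadjoint orbits.
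\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{alinea}
The subject of this paper is the Morse theory of moment maps.  Let a
torus act in a Hamiltonian fashion on a compact symplectic manifold
$M$.  By the work of Frankel \cite{frankel}, Atiyah \cite{atiyah},
Guillemin and Sternberg \cite{guillemin-sternberg} and Kirwan
\cite{kirwan} the components of the moment map are perfect Morse-Bott
functions.  The fixed point components therefore account both for the
vertices of the moment polytope and for the cohomology of $M$.  Lin and
Sjamaar \cite{lin-sjamaar} carried the convexity and Morse-Bott
theorems over to presymplectic manifolds, with topological applications
in view, and asked how much of the polytope is intrinsic to the
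symplectic leaf space.  We pursue a question in the same spirit in the
case where the leaf space is a compact manifold $M$: what trace do the
vertices and the critical manifolds leave on $M$ once the action has
been forgotten?

Our answer is that each critical manifold $F$ gives rise to a direct
factor of the generic quantum cohomology \emph{ring} of $M$, of the
same even and odd dimensions as $H^*(F)$.  Thus every compact
symplectic manifold that admits a Hamiltonian circle action with
isolated fixed points has generically semisimple quantum cohomology.
The theorem is stated and proved in Section \ref{section;split}.
\end{alinea}

\begin{alinea}
For \emph{equivariant} quantum cohomology such a splitting is a familiar
consequence of localization; see Givental \cite{givental}.  It requires
inverting the equivariant parameters, however, and on the face of it
says nothing about the ordinary theory, where those parameters are
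zero.  Our main observation is that the equivariant parameters can be
absorbed in a change of the variables of the big quantum product.

The change of variables is generated by the logarithms of the elements
that Seidel \cite{seidel} attached to Hamiltonian loops.  The identity
on which this rests, Proposition \ref{proposition;seidel}, is a
first-order form of the intertwining property of the shift operators of
Okounkov and Pandharipande \cite{okounkov-pandharipande}, Braverman,
Maulik and Okounkov \cite{braverman-maulik-okounkov} and Iritani
\cite{iritani;shift}.  We derive it directly from associativity, which
makes it available for all compact symplectic manifolds.  The other
ingredient is the calculus of Hertling and Manin
\cite{hertling-manin;weak}, and the idea of absorbing a parameter is
modelled on their theory of unfoldings \cite{hertling-manin;unfoldings}.
\end{alinea}

\begin{alinea}
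Generic semisimplicity is the condition that figures in Dubrovin's
conjecture \cite{dubrovin} and in Teleman's reconstruction of higher
genus invariants \cite{teleman}.  It was established for toric manifolds
by Iritani \cite{iritani;convergence}, and for various homogeneous
spaces by Galkin, Mellit and Smirnov \cite{galkin-mellit-smirnov}, Perrin
and Smirnov \cite{perrin-smirnov} and others.  For algebraic actions on
smooth projective varieties our splitting can also be extracted from
Iritani's blowup theorem \cite{iritani;blowups}, in the form given to it
by Katzarkov, Kontsevich, Pantev and Yu
\cite{katzarkov-kontsevich-pantev-yu}, together with weak factorization
and the Bia{\l}ynicki-Birula decomposition.  That route depends on
birational geometry, which is not at our disposal here.  The change of
variables appears to be new in this generality even for projective
varieties.
\end{alinea}

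\begin{alinea}
In Section \ref{section;isolated} we show that a single isolated fixed
point forces the existence of a Calabi quasimorphism, and that a
manifold with finitely many fixed points is rationally connected and
has finite Hofer-Zehnder capacity.  Section \ref{section;example}
contains examples.  There we use the nonabelian case of the theorem to
prove that the big quantum cohomology of every coadjoint orbit is a
regular ring.  We leave two questions open.  We do not identify the
factor belonging to $F$ with the quantum cohomology of $F$, and we do
not treat leaf spaces that are not manifolds.
\end{alinea}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantum splitting}\label{section;split}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{alinea}\label{alinea;setup}
Throughout this section $(M,\omega)$ is a compact connected symplectic
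manifold of dimension $2m>0$ without boundary, and $G$ is a compact
connected Lie group acting on $M$ with equivariant moment map
$\Phi\colon M\to\lieg^*$.  We fix a maximal torus $T$ of $G$, with Lie
algebra $\liet$, dimension $l$ and Weyl group $W$.  By the
\emph{critical manifolds} we mean the connected components of the fixed
point set $M^T$, which is the critical set of a generic component of
the moment map $\Phi_T\colon M\to\liet^*$.  Our aim is to prove the
following result.
\end{alinea}

\begin{theorem}[quantum splitting theorem]\label{theorem;split}
Let $Q$ be the big quantum cohomology of $M$, let $Q_K$ be its generic
fibre, and let $Q_G$ be the $G$-equivariant big quantum cohomology.
\begin{enumerate}
\item\label{item;rigid}
There is a change of variables $u\colon\OO\to\OO_G$ whose Jacobian is an
isomorphism of $\OO_G$-algebras $Q_G^+\cong Q^+\otimes_{\OO,u}\OO_G$.
\item\label{item;split}
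There is a decomposition of $K$-algebras $Q_K=\prod_FA_F$, where $F$
runs over the critical manifolds and $A_F$ is isomorphic to $H^*(F;K)$
as a $\Z/2$-graded vector space.
\item\label{item;semisimple}
If $M^T$ is finite, then $Q_K$ is a product of copies of $K$.  In other
words, the quantum cohomology of $M$ is generically semisimple.
\end{enumerate}
\end{theorem}

The notation is set up in \ref{alinea;coefficients}--\ref{alinea;product}.
All that we take from Gromov-Witten theory is listed in
\ref{alinea;gw} and \ref{alinea;bundle}.  The two main steps of the
argument are carried out in \ref{alinea;identity} and
\ref{alinea;logarithm}, and the proof is completed in
\ref{alinea;proof}.

\begin{alinea}[Coefficients]\label{alinea;coefficients}
Cohomology has complex coefficients unless otherwise stated, and
superscripts $+$ and $-$ denote even and odd parts.  Let
$\xi_1,\dots,\xi_l$ be a basis of the exponential lattice of $T$ and
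$\lambda_1,\dots,\lambda_l$ the dual basis.  Then
$$
R_T=H^*(BT)=\CC[\lambda_1,\dots,\lambda_l],\qquad
R_G=H^*(BG)=R_T^W=\CC[f_1,\dots,f_l]
$$
for suitable homogeneous invariants $f_i$.  By Kirwan's formality
theorem \cite{kirwan}, $H_G=H_G^*(M)$ is a free $R_G$-module, and
$H_T=H_G\otimes_{R_G}R_T$ and $H^*(M)=H_G\otimes_{R_G}\CC$.  Hence the
pairing $g(a,b)=\int_Mab$ on $H_G$ is perfect over $R_G$.  We fix a
homogeneous basis $b_1=1,b_2,\dots,b_r$ of $H_G^+$ and use the same
letters for the resulting bases of $H_T^+$ and $H^+(M)$.

Let $\Lambda$ be the Novikov field of formal sums $\sum_ic_iq^{e_i}$
with $c_i\in\CC$ and real exponents $e_i\to\infty$.  It is algebraically
closed.  The sums with exponents $\ge0$ form a subring $\Lambda_0$, and
those with exponents $>0$ form its maximal ideal $\Lambda_+$.  Let
$\tau=(\tau_1,\dots,\tau_r)$ be variables and put
$$
\OO=\Lambda[[\tau]],\qquad\OO_T=\Lambda[[\lambda,\tau]],\qquad
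\OO_G=\OO_T^W=\Lambda[[f,\tau]].
$$
A \emph{change of variables} is a continuous $\Lambda$-algebra
homomorphism $u\colon\OO\to\OO_G$ such that the series $u_j=u(\tau_j)$
satisfy $u_j\equiv\tau_j$ modulo $(f_1,\dots,f_l)$.  Such a $u$ is
injective, and $\OO_G=\Lambda[[f,u]]$.  Its \emph{Jacobian} is the
$\OO_G$-linear map $b_i\mapsto\sum_j(\partial u_j/\partial\tau_i)b_j$.
\end{alinea}

\begin{alinea}[Gromov-Witten invariants]\label{alinea;gw}
Every compact Hamiltonian $G$-manifold has equivariant Gromov-Witten
invariants of genus zero
$$
\inner{a_1,\dots,a_n}_A\in R_G\qquad
(a_i\in H_G,\ A\in H_2(M;\Z),\ n\ge0).
$$
They are the fibrewise invariants of the Borel construction
$EG\times_GM\to BG$.  See \cite{givental} for the original definition and
\cite{ruan,le-ono,hirschi} for general symplectic manifolds.  They have
the following properties.
\begin{enumerate}
\renewcommand\theenumi{\alph{enumi}}
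\item\label{item;linear}
They are $R_G$-multilinear and graded symmetric, of degree
$\sum_i\deg a_i-2(m-3+n+c_1(A))$.  They commute with restriction to
closed connected subgroups, and for the trivial group they are the
ordinary invariants.
\item\label{item;effective}
Let $J$ be an invariant compatible almost complex structure.  The
invariants vanish unless $A$ is represented by a stable $J$-holomorphic
map of genus zero.  For $A=0$ they vanish unless $n=3$, and
$\inner{a,b,c}_0=\int_Mabc$.
\item\label{item;divisor}
For $A\ne0$ and $d\in H_G^2$ we have $\inner{1,a_1,\dots,a_n}_A=0$ and
$\inner{d,a_1,\dots,a_n}_A=d(A)\inner{a_1,\dots,a_n}_A$.
\item\label{item;wdvv}
Let $(h_i)$ and $(h^i)$ be dual bases of $H_G$.  For all $A$ and $n$ and
all $x\in H_G^+$ the expression
$$
\sum_{\substack{A_1+A_2=A\\n_1+n_2=n}}\sum_i\frac1{n_1!\,n_2!}
\inner{a,b,x^{\otimes n_1},h_i}_{A_1}
\inner{h^i,c,d,x^{\otimes n_2}}_{A_2}
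$$
is graded symmetric in $a$, $b$, $c$, $d$.
\end{enumerate}
\end{alinea}

\begin{alinea}[The quantum product]\label{alinea;product}
Write $\tau$ also for the class $\sum_j\tau_jb_j$.  The \emph{equivariant
big quantum cohomology} is the module $Q_G=H_G\otimes_{R_G}\OO_G$ with
the product $*$ defined by
$$
g(a*b,c)=\sum_A\sum_{n\ge0}\frac{q^{\omega(A)}}{n!}
\inner{a,b,c,\tau^{\otimes n}}_A.
$$
The sum makes sense by \ref{alinea;gw}\eqref{item;effective} and Gromov
compactness.  The product is associative and supercommutative with unit
$1$.  Replacing $G$ by $T$ gives $Q_T=Q_G\otimes_{\OO_G}\OO_T$.  Setting
$\lambda=0$ gives the \emph{big quantum cohomology}
$Q=H^*(M)\otimes\OO$.  Its \emph{generic fibre} is $Q_K=Q\otimes_\OO K$,
where $K$ is an algebraic closure of the fraction field of $\OO$.  We
stress that $Q$ and $Q_K$ depend only on $(M,\omega)$ and not on the
action.

We regard an element $X=\sum_jX_jb_j$ of $Q_T^+$ as the vector field
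$\partial_X=\sum_jX_j\,\partial/\partial\tau_j$, and we let it act on
$Q_T^+$ by differentiating coefficients.  Define an $\OO_T$-trilinear
map $t$ on $Q_T^+$ by
$t(b_i,b_j,b_k)=\partial(b_j*b_k)/\partial\tau_i$.  Since $g$ does not
depend on $\tau$, the form $g(t(X,Y,Z),U)$ is symmetric in all four
arguments.  The \emph{Lie derivative} of the product along $X$ is the
$\OO_T$-bilinear map
\begin{equation}\label{equation;lie}
\begin{split}
L_X(Y,Z)&=[X,Y*Z]-[X,Y]*Z-Y*[X,Z]\\
&=t(X,Y,Z)+(\partial_YX)*Z+Y*(\partial_ZX)-\partial_{Y*Z}X.
\end{split}
\end{equation}
The map $X\mapsto L_X$ is linear over $\Lambda[[\lambda]]$, and by the
Hertling-Manin identity (Lemma \ref{lemma;hertling-manin}) it is a
derivation:
\begin{equation}\label{equation;derivation}
L_{X*Y}=X*L_Y+Y*L_X.
\end{equation}
We can also differentiate the product with respect to the equivariant
parameters.  For $\xi\in\liet$ let $\delta_\xi$ be the derivation
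$\sum_i\lambda_i(\xi)\,\partial/\partial\lambda_i$, acting again on
coefficients.  Let $\mu_\xi$ be the $\OO_T$-bilinear map on $Q_T^+$ given
by $\mu_\xi(b_j,b_k)=\delta_\xi(b_j*b_k)$.
\end{alinea}

\begin{alinea}[The Seidel bundle]\label{alinea;bundle}
Let $\xi$ be an element of the exponential lattice of $T$.  It generates
a circle action on $M$, with which we form the bundle
$$
E=S^3\times_{S^1}M\longrightarrow\PP^1.
$$
The torus $T$ acts on $E$ fibrewise.  Minimal coupling gives $E$ a
symplectic form $\Omega$ which restricts to $\omega$ on the fibres and
for which the action is Hamiltonian.  It also gives an invariant
compatible almost complex structure $J_E$ for which the projection is
holomorphic.  Let $\eps\in H_T^2(E)$ be the pullback of the positive
generator of $H^2(\PP^1;\Z)$.  Then $\eps^2=0$, and $\eps(B)\ge0$ for
every class $B$ represented by a $J_E$-holomorphic stable map.

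The Borel construction of $E$ is a bundle with fibre $M$ over
$\PP^1\times BT$.  It is pulled back from the Borel construction of $M$
by a map $\PP^1\times BT\to BT$.  For one of the two choices of direction
of the Hopf action, which we adopt, this map induces the homomorphism
$$
\psi\colon R_T\to R_T[\eps]/(\eps^2),\qquad\psi(p)=p+\eps\,\delta_\xi p.
$$
Let $\tilde b_j\in H_T^+(E)$ be the pullback of $b_j$.  The classes
$\tilde b_j$ and $\eps\tilde b_j$ form an $R_T$-basis of $H_T^+(E)$.  If
$\int_{\PP^1}$ denotes the coefficient of $\eps$, then
\begin{equation}\label{equation;pairing}
\int_E\eps^k\tilde b_i\tilde b_j=
\int_{\PP^1}\eps^k\psi\bigl(g(b_i,b_j)\bigr).
\end{equation}
Besides the properties in \ref{alinea;gw}, applied to $E$, we need two
standard facts.

The first is the base change property of fibrewise invariants
\cite{ruan,le-ono}.  If $\eps(B)=0$, then
\begin{equation}\label{equation;fibre}
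\inner{\eps^{k_1}\tilde b_{j_1},\dots,\eps^{k_n}\tilde b_{j_n}}^E_B=
\sum_{A\mapsto B}\int_{\PP^1}\eps^{k_1+\dots+k_n}\,
\psi\bigl(\inner{b_{j_1},\dots,b_{j_n}}_A\bigr),
\end{equation}
where the sum is over the classes $A\in H_2(M;\Z)$ with image $B$.
(Stable maps of class $B$ lie in the fibres of $E$.  The horizontal part
of their linearized operator is the Cauchy-Riemann operator of a trivial
line bundle in genus zero, which is surjective.  So the moduli space and
its obstruction spaces are those of the fibrewise problem over
$\PP^1\times BT$, and the latter is pulled back from $BT$.)

The second is the invertibility of the Seidel element, proved in
\cite{seidel,lalonde-mcduff-polterovich} under positivity assumptions and
by McDuff \cite{mcduff} in general.  Let $\iota\colon M\to E$ be the
inclusion of a fibre.  Define $s_0\in H^+(M;\Lambda)$ in terms of
ordinary invariants by
\begin{equation}\label{equation;small-seidel}
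\int_Ms_0\,a=\sum_{\eps(B)=1}q^{\Omega(B)}\inner{\iota_*a}^E_B.
\end{equation}
Then $s_0$ is invertible for the small quantum product, that is, the
product at $\lambda=0$ and $\tau=0$.
\end{alinea}

\begin{alinea}[The Seidel vector field]\label{alinea;identity}
The first step is to show that $s_0$ extends to a vector field which,
up to a factor, deforms the product in the same way as $\delta_\xi$
does.

\begin{subproposition}\label{proposition;seidel}
For every $\xi$ in the exponential lattice there is an invertible element
$s\in Q_T^+$ such that $L_s=s*\mu_\xi$.
\end{subproposition}

\begin{proof}
We identify $H_T^+(E)\otimes_{R_T}\OO_T$ with $Q_T^+\oplus\eps Q_T^+$ as
an $\OO_T[\eps]$-module by sending $\tilde b_j$ to $b_j$.  Consider the
equivariant quantum product of $E$ at the point
$\tilde\tau=\sum_j\tau_j\tilde b_j$, and sort its terms according to the
degree $\eps(B)\ge0$.  Let $\circ$ be the part of degree $0$.  By
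\eqref{equation;pairing} and \eqref{equation;fibre} it is bilinear over
$\OO_T[\eps]$, and its structure constants are obtained by applying
$\psi$ to those of $*$.  That is to say, for $a$, $b\in Q_T^+$,
\begin{equation}\label{equation;vertical}
a\circ b=a*b+\eps\mu_\xi(a,b),\qquad a\circ\eps b=\eps(a*b),\qquad
\eps a\circ\eps b=0.
\end{equation}
We record the part of degree $1$ by means of the symmetric
$\OO_T$-multilinear forms
$$
\{x_1,\dots,x_k\}=\sum_{\eps(B)=1}\sum_{n\ge0}\frac{q^{\Omega(B)}}{n!}
\inner{x_1,\dots,x_k,\tilde\tau^{\otimes n}}^E_B.
$$
The divisor equation \ref{alinea;gw}\eqref{item;divisor} gives
\begin{equation}\label{equation;eps}
\{\eps,x_1,\dots,x_k\}=\{x_1,\dots,x_k\}.
\end{equation}
If $a\in Q_T^+$ and the $x_i$ do not depend on $\tau$, then by definition
\begin{equation}\label{equation;insert}
\{a,x_1,\dots,x_k\}=\partial_a\{x_1,\dots,x_k\}.
\end{equation}
Now apply \ref{alinea;gw}\eqref{item;wdvv} to $E$ and collect the terms
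of degree $1$.  Odd classes do not intervene, because an invariant with
exactly one odd entry has odd degree and so vanishes.  The result is that
\begin{equation}\label{equation;cocycle}
\{x\circ y,z,w\}+\{x,y,z\circ w\}\quad
\text{is symmetric in $x$, $y$, $z$, $w$.}
\end{equation}

Define $s\in Q_T^+$ by $g(s,c)=\{\eps c\}$ for all $c\in Q_T^+$.  At
$\lambda=0$ the class $\eps\tilde b_j$ becomes $\iota_*b_j$, so modulo
the maximal ideal of $\OO_T$ the element $s$ is equal to the element
$s_0$ of \eqref{equation;small-seidel}.  As $\OO_T$ is local, $s$ is
invertible.  We assert that for all $a$, $c\in Q_T^+$
\begin{equation}\label{equation;two-point}
\{a,\eps c\}=g(\partial_as,c),\qquad\{\eps a,\eps c\}=g(s,a*c).
\end{equation}
Both sides of the first equality are $\OO_T$-bilinear, and for basis
vectors it is a case of \eqref{equation;insert}.  For the second, compare
the quadruples $(\eps,a,\eps c,\eps)$ and $(\eps,\eps,a,\eps c)$ in
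\eqref{equation;cocycle}.  In view of \eqref{equation;vertical} this
yields $\{\eps a,\eps c,\eps\}=\{\eps,\eps,\eps(a*c)\}$, and
\eqref{equation;eps} finishes the proof of \eqref{equation;two-point}.

Next let $a$, $b$, $c$ be basis vectors and compare the quadruples
$(\eps,a,b,\eps c)$ and $(\eps,\eps c,a,b)$.  Using
\eqref{equation;vertical} and \eqref{equation;eps} again we find
\begin{equation}\label{equation;four}
\{b,\eps a,\eps c\}+\{a,\eps(b*c)\}=
\{a*b,\eps c\}+\{\eps\mu_\xi(a,b),\eps c\}.
\end{equation}
By \eqref{equation;insert} and \eqref{equation;two-point} the first term
is
$$
\partial_b\,g(s,a*c)=g(\partial_bs,a*c)+g\bigl(s,t(b,a,c)\bigr)=
g\bigl(a*\partial_bs+t(s,a,b),c\bigr).
$$
By \eqref{equation;two-point} the other three terms are, in order,
$$
g\bigl((\partial_as)*b,c\bigr),\qquad g(\partial_{a*b}s,c),\qquad
g\bigl(s*\mu_\xi(a,b),c\bigr).
$$
Since $g$ is perfect, \eqref{equation;four} amounts to
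$$
t(s,a,b)+(\partial_as)*b+a*\partial_bs-\partial_{a*b}s=s*\mu_\xi(a,b).
$$
The left-hand side is $L_s(a,b)$ by \eqref{equation;lie}.
\end{proof}
\end{alinea}

\begin{alinea}[Logarithms]\label{alinea;logarithm}
The second step is to remove the factor $s$ by taking a logarithm.

\begin{subproposition}\label{proposition;logarithm}
For every $\xi$ in the exponential lattice there is an element
$v\in Q_T^+$ such that $L_v=\mu_\xi$.
\end{subproposition}

\begin{proof}
Let $s$ be as in Proposition \ref{proposition;seidel} and let $\m$ be the
maximal ideal of $\OO_T$.  The quotient $Q_T^+/\m Q_T^+$ is a
finite-dimensional commutative algebra over the algebraically closed
field $\Lambda$, hence a product of local algebras.  Since $\OO_T$ is
complete, its primitive idempotents lift to orthogonal idempotents
$e_1,\dots,e_k\in Q_T^+$ with sum $1$.  Let $c_i\in\Lambda^\times$ be the
eigenvalue of $s_0$ on the $i$th local factor and put $c=\sum_ic_ie_i$.
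Then $s=c*(1+y)$, where some power of $y$ lies in $\m Q_T^+$.  Hence the
series
$$
v=\log(1+y)=\sum_{n\ge1}\frac{(-1)^{n-1}}{n}\,y^{*n}
$$
converges $\m$-adically.

For an idempotent $e$ the rule \eqref{equation;derivation} reads
$L_e=2e*L_e$.  Multiplying by $e$ gives $e*L_e=0$, and hence $L_e=0$.  It
follows that $L_c=0$ and $L_s=c*L_y$.  The map $X\mapsto L_X$ lowers the
$\m$-adic order by at most one, so we may apply it to the series for $v$
term by term.  We obtain
$$
L_v=(1+y)^{-1}*L_y=s^{-1}*L_s=\mu_\xi,
$$
as required.
\end{proof}
\end{alinea}

\begin{alinea}[Proof of the splitting theorem]\label{alinea;proof}
We use the notion of the \emph{type} of a finite algebra over a domain,
which is the list of the even and odd dimensions of the indecomposable
factors of its geometric generic fibre.  (See Appendix
\ref{section;algebra}.)

\begin{proof}[Proof of Theorem \ref{theorem;split}]
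\eqref{item;rigid}~Let $v_i$ be the element that Proposition
\ref{proposition;logarithm} attaches to $\xi_i$, and put
$w=\sum_i\lambda_iv_i$.  Then
$$
L_w=\sum_i\lambda_i\mu_{\xi_i},
$$
and the right-hand side is the derivative of the product along the radial
vector field $\sum_i\lambda_i\,\partial/\partial\lambda_i$.  The Weyl
group acts on $Q_T^+$ through the variables $\lambda$ and fixes the
$\tau_j$, the $b_j$, the product and the radial vector field.  So after
averaging we may assume that $w$ is $W$-invariant.  It still vanishes at
$\lambda=0$.  The vector field
$$
V=\sum_i\lambda_i\frac\partial{\partial\lambda_i}-\partial_w
$$
then preserves the product, in the sense that
\begin{equation}\label{equation;preserve}
[V,X*Y]=[V,X]*Y+X*[V,Y]\qquad\text{for all $X$, $Y\in Q_T^+$.}
\end{equation}

For each $j$ there is a unique $u_j\in\OO_T$ which is annihilated by $V$
and is equal to $\tau_j$ at $\lambda=0$.  Indeed, if a superscript $(k)$
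denotes the part of degree $k$ in $\lambda$, these conditions are
equivalent to the recursion
$$
u_j^{(0)}=\tau_j,\qquad
k\,u_j^{(k)}=\sum_{i=1}^k\partial_{w^{(i)}}u_j^{(k-i)}.
$$
By uniqueness $u_j$ is $W$-invariant.  Thus the $u_j$ define a change of
variables $u\colon\OO\to\OO_G$.

In the coordinates $(\lambda,u)$ we have
$V=\sum_i\lambda_i\,\partial/\partial\lambda_i$.  The coordinate fields
$\partial/\partial u_j$ form a basis of $Q_T^+$ and commute with $V$.  By
\eqref{equation;preserve} the structure constants of the product in this
basis are annihilated by $V$, and are therefore power series in $u$
alone.  We can find these series by setting $\lambda=0$, where $u=\tau$,
$\partial/\partial u_j=b_j$ and $Q_T=Q$.  They are the structure
constants of $Q^+$ with $u$ substituted for $\tau$.  Since
$b_i=\sum_j(\partial u_j/\partial\tau_i)\,\partial/\partial u_j$, this
says that the Jacobian is an algebra isomorphism over $\OO_T$.  The
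Jacobian is defined and invertible over $\OO_G$, so it is an algebra
isomorphism over $\OO_G$ as well.

\eqref{item;split}~We begin by showing that $Q$ and $Q_T$ have the same
type.  Let $K_T$ be an algebraic closure of the fraction field of
$\OO_T$, and extend $u$ to an embedding $K\to K_T$.  Choose
$x\in H^+(M)$ whose eigenvalues $\kappa_1,\dots,\kappa_\nu\in K$ on the
local factors of $Q_K^+$ are distinct.  Let $x_T\in Q_T^+$ correspond to
$x\otimes1$ under the isomorphism \eqref{item;rigid}.  The indecomposable
factors of $Q_K$ and of $Q_T\otimes K_T$ are the generalized eigenspaces
of $x$ and of $x_T$, respectively, for the eigenvalues $\kappa_i$.  Their
even dimensions agree by \eqref{item;rigid}.  Let $\chi$ be the
characteristic polynomial of $x_T$ on the free module $Q_T^-$.  Its roots
are among the $\kappa_i$, so its coefficients are elements of
$\Lambda[[\lambda,u]]$ which are algebraic over $\Lambda[[u]]$.  Such
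elements are annihilated by every derivation that annihilates
$\Lambda[[u]]$, and so they lie in $\Lambda[[u]]$.  Setting $\lambda=0$
we see that $\chi$ is the image under $u$ of the characteristic
polynomial of $x$ on $Q^-$.  Hence the odd dimensions agree too.

It remains to split $Q_T$.  Fix a $G$-invariant compatible almost complex
structure on $M$, and let $\Gamma\subset[0,\infty)$ be the monoid
generated by the areas of its holomorphic spheres.  By Gromov compactness
$\Gamma$ has finitely many elements below any given bound.  For a domain
$k$ let $k[[\Gamma,\tau]]$ be the domain of formal series in $\tau$ and
the powers $q^e$, $e\in\Gamma$, with coefficients in $k$.  The structure
constants of $Q_T$ lie in the subring $D=R_T[[\Gamma,\tau]]$ of $\OO_T$,
so they define a $D$-algebra $Q_D$.  Now take $k$ to be the fraction
field of $R_T$ and put $D'=k[[\Gamma,\tau]]$.  By Lemma \ref{lemma;type}
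the algebras $Q_T$, $Q_D$ and $Q_D\otimes_DD'$ all have the same type.

The ring $D'$ is local with residue field $k$, and it is complete for the
filtration by total degree in $q$ and $\tau$.  By
\ref{alinea;gw}\eqref{item;effective} the reduction of $Q_D\otimes_DD'$
to $k$ is $H_T\otimes_{R_T}k$ with the cup product.  According to the
localization theorem \cite{atiyah-bott} this is the product of algebras
$\prod_FH^*(F;k)$.  Lifting the idempotents we get a decomposition
$Q_D\otimes_DD'=\prod_FA'_F$, where $A'_F$ is a free $D'$-module whose
even and odd ranks are the dimensions of $H^+(F)$ and $H^-(F)$.  Since
$Q$ has the same type, the indecomposable factors of $Q_K$ can be
collected into algebras $A_F$ of these dimensions.

\eqref{item;semisimple}~If $F$ is a point, then $A_F=K$.
\end{proof}
\end{alinea}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vertices and isolated fixed points}\label{section;isolated}
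%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{alinea}
In this section we draw some geometric conclusions from Theorem
\ref{theorem;split}.  The hypotheses and notation of
\ref{alinea;setup} remain in force.
\end{alinea}

\begin{alinea}[The moment polytope]
Let $\nu(M)$ be the number of indecomposable factors of $Q_K$.  This
number is defined without reference to any group, and so it limits all
Hamiltonian actions on $M$ at once.

\begin{subcorollary}
There are at most $\nu(M)$ critical manifolds, and the polytope
$\Phi_T(M)$ has at most $\nu(M)$ vertices.  If the action is effective,
then the rank of $G$ is less than $\nu(M)$.
\end{subcorollary}

\begin{proof}
The factors $A_F$ are nonzero, which gives the first assertion.  The
polytope is the convex hull of the points $\Phi_T(F)$, and for an
effective action it has dimension $l$; see
\cite{atiyah,guillemin-sternberg}.
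\end{proof}
\end{alinea}

\begin{alinea}[Quasimorphisms]
The structure constants of $Q$ lie in $\Lambda_0[[\tau]]$, so we can
substitute any $\beta\in H^+(M)\otimes\Lambda_+$ for $\tau$.  This gives
the \emph{bulk-deformed} quantum cohomology $Q_\beta$, an algebra over
$\Lambda$.  A theorem of Entov and Polterovich \cite{entov-polterovich},
as extended by Usher \cite{usher} and by Fukaya, Oh, Ohta and Ono
\cite{fukaya-oh-ohta-ono}, states the following.  If some $Q_\beta$ has a
direct factor isomorphic to $\Lambda$, then $M$ carries a symplectic
quasi-state and the universal cover of its Hamiltonian diffeomorphism
group carries a Calabi quasimorphism.  In these references the hypothesis
is verified for toric manifolds and, in \cite{usher}, for blowups at a
point.

\begin{subtheorem}\label{theorem;quasimorphism}
Suppose that $M^T$ has $k\ge1$ isolated points.  Then there is a $\beta$
such that $\Lambda^k$ is a direct factor of $Q_\beta$.  In particular $M$
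carries a symplectic quasi-state, and the universal cover of its
Hamiltonian diffeomorphism group carries a Calabi quasimorphism.
\end{subtheorem}

\begin{proof}
Choose $x\in H^+(M)$ with distinct eigenvalues on the local factors of
$Q_K^+$.  By Theorem \ref{theorem;split}\eqref{item;split} its
characteristic polynomial on $Q$ has at least $k$ simple roots in $K$.
By Lemma \ref{lemma;specialize} its characteristic polynomial on
$Q_\beta$ has at least $k$ simple roots for some $\beta$.  As $x$ is
central, its generalized eigenspaces are direct factors of $Q_\beta$, and
those of dimension one are isomorphic to $\Lambda$.
\end{proof}

No condition is imposed on the other critical manifolds.
\end{alinea}

\begin{alinea}[Rational curves and closed leaves]
Let $\pt\in H^{2m}(M)$ be the class of a point.  One calls $M$
\emph{symplectically rationally connected} if some ordinary invariant
$\inner{\pt,\pt,a_1,\dots,a_n}_A$ is nonzero.  By a theorem of Lu
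\cite{lu} (see also \cite{usher}), a nonzero invariant of this form with
$A\ne0$ and even classes $a_i$ bounds the Hofer-Zehnder capacity of $M$
by $\omega(A)$.

\begin{subtheorem}\label{theorem;connected}
Suppose that $M^T$ is finite.
\begin{enumerate}
\item\label{item;connected}
$M$ is symplectically rationally connected and has finite Hofer-Zehnder
capacity.
\item\label{item;leaf}
Let $h\colon M\to\R$ be any smooth function.  For almost every regular
value $c\in h(M)$ the null foliation of the presymplectic manifold
$h^{-1}(c)$ has a compact leaf.
\end{enumerate}
\end{subtheorem}

\begin{proof}
\eqref{item;connected}~By Theorem
\ref{theorem;split}\eqref{item;semisimple} the algebra $Q_K$ has no
nonzero nilpotents, so $\pt*\pt\ne0$.  Hence an invariant of the required
form is nonzero, and its class $A$ is nonzero because $\pt\cup\pt=0$.

\eqref{item;leaf}~This is the conclusion of the almost existence theorem
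\cite[\S\,4.2]{hofer-zehnder}, whose hypothesis is the finiteness of the
capacity.
\end{proof}
\end{alinea}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{section;example}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{alinea}[The two-sphere]
Let the circle act by rotation on the sphere of area $1$.  Take $b_1=1$,
and let $b_2=x$ be the class of the pole at which the weight is
$\lambda$.  Then $x*x=\lambda x+qe^{\tau_2}$, so for the generator $\xi$
dual to $\lambda$ we have $\mu_\xi(x,x)=x$.  The invertible element
$s=x-\lambda$ satisfies
$$
L_s(x,x)=t(s,x,x)=qe^{\tau_2}=s*\mu_\xi(x,x),
$$
which is the identity of Proposition \ref{proposition;seidel}.
\end{alinea}

\begin{alinea}[Failure of semisimplicity]
Theorem \ref{theorem;split}\eqref{item;semisimple} is false for the small
quantum product.  The Grassmannian of isotropic planes in a complex
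symplectic space of dimension six is a coadjoint orbit, and so has
finitely many fixed points, but its small quantum cohomology is not
semisimple \cite{galkin-mellit-smirnov}.  The moment map cannot be
dispensed with either.  Tolman \cite{tolman;non-hamiltonian} has
constructed a non-Hamiltonian symplectic circle action with isolated
fixed points on a compact manifold.  This manifold has $H^1\ne0$, so its
quantum cohomology contains nonzero nilpotents.
\end{alinea}

\begin{alinea}[Multiplicity-free manifolds]
The Hamiltonian $G$-manifold $M$ is \emph{multiplicity-free} if every
fibre of $\Phi$ is contained in a single orbit.  In that case $M^T$ is
finite.  Indeed, $\Phi$ maps a critical manifold $F$ into
$(\lieg^*)^T=\liet^*$, and $\Phi_T$ is constant on $F$.  So $\Phi$ is
constant on $F$ and $F$ is contained in an orbit.  An orbit has finitely
many $T$-fixed points, so $F$ is a point.

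Thus every compact connected multiplicity-free manifold has generically
semisimple quantum cohomology and satisfies the conclusions of Theorems
\ref{theorem;quasimorphism} and \ref{theorem;connected}.  This class
contains the toric manifolds, the coadjoint orbits, and Woodward's
manifolds without invariant K\"ahler structure \cite{woodward}.  The same
conclusions hold for all compact Hamiltonian GKM manifolds, whose fixed
points are isolated by definition.
\end{alinea}

\begin{alinea}[Coadjoint orbits]
Part \eqref{item;rigid} of Theorem \ref{theorem;split} also gives
information at $\tau=0$, where the quantum cohomology need not be
semisimple.  The next result was proved by Perrin and Smirnov
\cite{perrin-smirnov} for the special homogeneous spaces that algebraic
geometers call coadjoint varieties.  The mirror theorem of Hinault, Li,
Yu, Zhang and Zhang \cite{hinault-li-yu-zhang-zhang} is closely related.

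\begin{subtheorem}
The big quantum cohomology $Q$ of every coadjoint orbit of $G$ is a
regular ring.
\end{subtheorem}

\begin{proof}
Write the orbit as $M=G/L$, where $L$ is connected and contains $T$.
Then $H_G=H^*(BL)$ is a polynomial algebra on $l$ homogeneous generators
$x_1,\dots,x_l$.  Every nonconstant holomorphic curve for the invariant
K\"ahler structure has positive first Chern number.  It follows from
\ref{alinea;gw}\eqref{item;linear} and \eqref{item;effective} that at
$\tau=0$ the quantum product is defined on $S=H_G\otimes_\CC\Lambda$ and
differs from the cup product by terms of lower degree.  By induction on
the degree, the $x_i$ generate $S$ as a $\Lambda$-algebra.  Hence every
maximal ideal of $S$ is generated by $l$ elements.

Let $\n$ be a maximal ideal of $Q_G$.  It contains the $f_i$ and the
$\tau_j$.  The quotient $Q_G/\tau Q_G$ is the completion of $S$ at the
ideal $(f_1,\dots,f_l)$, so $\n$ is generated by the $\tau_j$ and by
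lifts of the generators of a maximal ideal of $S$.  That makes $l+r$
elements.  Since $Q_G$ is finite and free over $\OO_G$, its localization
at $\n$ has dimension $l+r$.  Therefore $Q_G$ is regular.  Theorem
\ref{theorem;split}\eqref{item;rigid} identifies $Q_G$ with the power
series ring $Q[[f_1,\dots,f_l]]$, and so $Q$ is regular.
\end{proof}
\end{alinea}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hertling-Manin identity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following identity is due to Hertling and Manin
\cite{hertling-manin;weak}.  We include a proof in the notation of
\ref{alinea;product}.

\begin{lemma}\label{lemma;hertling-manin}
$L_{X*Y}=X*L_Y+Y*L_X$ for all $X$, $Y\in Q_T^+$.
\end{lemma}

\begin{proof}
Differentiating the associative law in the direction $U$ shows that
\begin{equation}\label{equation;associative}
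t(U,A,B)*C+t(U,A*B,C)\quad\text{is symmetric in $A$, $B$, $C$.}
\end{equation}
Let $N$ be the value of $L_{X*Y}-X*L_Y-Y*L_X$ on a pair $(a,b)$.  Expand
$N$ by means of \eqref{equation;lie} and the rule
$$
\partial_a(X*Y)=t(a,X,Y)+(\partial_aX)*Y+X*\partial_aY.
$$
The terms that contain derivatives of $X$ or $Y$ cancel, and there remains
\begin{multline*}
N=t(X*Y,a,b)+t(a,X,Y)*b-X*t(Y,a,b)\\
+a*t(b,X,Y)-t(a*b,X,Y)-Y*t(X,a,b).
\end{multline*}
By \eqref{equation;associative} with $U=a$ the first three terms add up
to $t(a,Y*b,X)$.  By \eqref{equation;associative} with $U=X$ the last
three add up to $-t(X,b*Y,a)$.  Since $t$ is symmetric, $N=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some finite algebras}\label{section;algebra}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $D$ be a domain containing $\CC$ and let $A$ be a supercommutative
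$D$-algebra whose even and odd parts are free of finite rank.  Let $k$ be
an algebraically closed field containing $D$.  Then $A^+\otimes_Dk$ is a
product of local algebras.  If $e_1,\dots,e_\nu$ are its primitive
idempotents, the \emph{indecomposable factors} of $A\otimes_Dk$ are the
ideals $e_i(A\otimes_Dk)$.  The \emph{type} of $A$ is the unordered list
of the pairs formed by their even and odd dimensions.

An even element has a single eigenvalue on each factor, and these
eigenvalues are distinct linear functions of the element.  It follows
that a generic complex linear combination of a basis of $A^+$ has
distinct eigenvalues on distinct factors.  Its generalized eigenspaces
are then exactly the factors.

\begin{lemma}\label{lemma;type}
The type does not depend on $k$.  If $D'$ is a domain containing $D$,
then $A$ and $A\otimes_DD'$ have the same type.
\end{lemma}

\begin{proof}
The field $k$ contains an algebraic closure $k_0$ of the fraction field
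of $D$.  A finite-dimensional commutative local $k_0$-algebra has a
nilpotent ideal of codimension one, and therefore remains local after
extension of scalars to $k$.  This proves the first assertion.  For the
second, take $k$ to contain $D'$.
\end{proof}

\begin{lemma}\label{lemma;specialize}
Let $\chi$ be a monic polynomial with coefficients in $\Lambda_0[[\tau]]$
which has at least $n$ simple roots in $K$.  There exists
$\beta\in\Lambda_+^r$ such that the polynomial obtained by setting
$\tau=\beta$ has at least $n$ simple roots in $\Lambda$.
\end{lemma}

\begin{proof}
The monic polynomials of a given degree with fewer than $n$ simple roots
form a Zariski closed set defined over the rationals.  Indeed, this set
is the image of a finite union of diagonal subspaces under the finite map
that sends the roots to the coefficients.  One of its defining equations
takes a nonzero value
$p=\sum_\alpha p_\alpha\tau^\alpha\in\Lambda_0[[\tau]]$ at $\chi$, and it
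is enough to find $\beta$ with $p(\beta)\ne0$.

For $p_\alpha\ne0$ let $e_\alpha\ge0$ be the least exponent of $q$ that
occurs in $p_\alpha$.  As $w$ ranges over the cube $[1,2]^r$, only
finitely many $\alpha$ ever minimize $e_\alpha+w\cdot\alpha$.  So for
generic $w$ the minimum is attained exactly once, and then
$\beta=(q^{w_1},\dots,q^{w_r})$ has the desired property.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
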